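\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\usepackage[margin=2.6cm]{geometry}
\usepackage{theorem}
\theoremstyle{plain}
\theorembodyfont{\itshape}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\def\PVI{\mathrm{P}_{\mathrm{VI}}}
\def\RH{\mathrm{RH}}
\def\M{\mathcal{M}}
\def\Sol{\mathcal{S}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\ka{\kappa}
\def\lam{\lambda}
\def\om{\omega}
\def\si{\sigma}
\def\th{\theta}
\def\ve{\varepsilon}
\def\ii{\mathrm{i}}
\def\re{\operatorname{Re}}
\def\tr{\operatorname{Tr}}
\def\proof{\noindent{\it Proof}. }
\def\qed{\hfill$\Box$\par\medskip}

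\title{\bf Branches of Solutions to Painlev\'e VI \\ Over a Single Point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
By a theorem of Iwasaki, finite branching around a fixed singular point forces a solution of the sixth Painlev\'e equation to have a convergent Puiseux expansion there. We draw the same conclusion from a much weaker hypothesis: the initial values of the branches at one point satisfy one algebraic relation. The only exceptions are Riccati solutions and an explicit set of Picard solutions. In particular, for all parameters, a solution is algebraic if and only if it takes finitely many values at a given point $z_0$, provided that the Legendre curve of modulus $z_0$ has no complex multiplication. This proviso is necessary. More generally, apart from such exceptions, every infinite orbit of every subgroup of the nonlinear monodromy group is Zariski dense in the space of initial conditions. The proof rests on the divergence of WKB periods along every algebraic curve in that space.
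\end{abstract}

\section{Introduction} \label{sec:intro}

This article asks how little one needs to know about the branches of a solution to Painlev\'e VI in order to conclude that it is algebraic, locally or globally. The known criteria assume that there are finitely many branches. We show that it is enough to inspect the branches at a {\sl single point} and to find a {\sl single algebraic relation} there, and we determine all solutions for which this test fails.

The equation $\PVI(\ka)$ is the Hamiltonian system
\begin{equation} \label{eqn:PVI}
\frac{dq}{dz}=\frac{\partial \mathcal H}{\partial p},\qquad
\frac{dp}{dz}=-\frac{\partial \mathcal H}{\partial q}
\end{equation}
on $Z=\P^1-\{0,1,\infty\}$. Here $\ka=(\ka_0,\dots,\ka_4)\in\C^5$ satisfies $2\ka_0+\ka_1+\ka_2+\ka_3+\ka_4=1$ and, with $q_a=q-a$,
\[
z(z-1)\mathcal H=q_0q_1q_zp^2-\{\ka_1q_1q_z+(\ka_2-1)q_0q_1+\ka_3q_0q_z\}p+\ka_0(\ka_0+\ka_4)q_z .
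\]
Fix any point $z_0\in Z$. The solution germs at $z_0$ are the points of Okamoto's space of initial conditions $\M=\M_{z_0}(\ka)$. This is an algebraic surface on which $q(z_0)$ and $q'(z_0)$ are birational coordinates. Continuation along a loop $\ga\in\Gamma:=\pi_1(Z,z_0)$ defines the nonlinear monodromy $\ga_*:\M\to\M$, and the branches of $Q\in\M$ form its $\Gamma$-orbit. A {\sl basic} loop follows a path to the vicinity of $0$, $1$ or $\infty$, turns once around that point and returns along the same path. A nontrivial loop is {\sl elementary} if it is a power of a basic loop, and {\sl non-elementary} otherwise.

\begin{definition} \label{def:branch}
Let $\ga$ be a basic loop. The germs $\ga_*^nQ$ $(n\in\Z)$ are the branches of $Q$ {\sl around} the corresponding fixed singular point. We call $Q$ a {\sl finite branch} solution there if they are finite in number. We call it an {\sl algebraic branch} solution if $q$ and $p$ have convergent Puiseux expansions there with finitely many negative powers.
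\end{definition}

\begin{theorem}[Iwasaki \cite{Iwasaki}] \label{thm:iwasaki}
For every $\ka$, finite branch solutions are algebraic branch solutions, and solutions with a finite $\Gamma$-orbit are algebraic.
\end{theorem}

The finite $\Gamma$-orbits were later classified by Lisovyy and Tykhyy \cite{LT}. The global half of Theorem \ref{thm:iwasaki} was extended, under some technical conditions, to Garnier systems and to higher rank and genus by Cousin \cite{Cousin} and by Cousin and Heu \cite{CH}. All these results start from a finite orbit. A finite set lies on an algebraic curve, and so does any set on which $q(z_0)$ takes finitely many values. This suggests a stronger question.

\begin{problem} \label{prob:main}
Does Theorem \ref{thm:iwasaki} remain true if the branches are only assumed to lie on some algebraic curve in $\M$, possibly a reducible one?
\end{problem}

Two classical families have to be taken into account. The Riccati solutions fill an invariant compact curve in $\M$, so they must be left aside. The other family is due to Picard. Let $\Lambda_z\subset\C$ be the period lattice of $du=d\xi/\sqrt{\xi(\xi-1)(\xi-z)}$, so that $\xi=\xi(u;z)=4\wp(u;\Lambda_z)+(1+z)/3$. Put $\Lambda=\Lambda_{z_0}$ and $E=\C/\Lambda$. Let $\al,\be$ be a basis of $\Lambda$, continued to periods $\al(z),\be(z)$, and put $\tau=\be/\al$.

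\begin{definition} \label{def:picard}
We call $\ka$ a {\sl Picard parameter} if $\ka_1,\dots,\ka_4$ are integers with even sum, or all lie in $\Z+1/2$. A B\"acklund transformation then takes $\ka$ to $\ka^\circ=(1/2,0,0,0,0)$, and takes any non-Riccati solution to one of the form
\begin{equation} \label{eqn:picard}
q(z)=\xi(\nu_1\al(z)+\nu_2\be(z);z),\qquad \nu=(\nu_1,\nu_2)\in\C^2-(\tfrac12\Z)^2 .
\end{equation}
We call $\nu$ the {\sl label} of the solution. It is defined up to sign and modulo $\Z^2$.
\end{definition}

Problem \ref{prob:main} has the following complete answer.

\begin{theorem} \label{thm:main}
Let $\ka$ and $z_0$ be arbitrary and let $Q\in\M$ be a non-Riccati solution.
\begin{enumerate}
\item Suppose that the branches of $Q$ around a fixed singular point lie on an algebraic curve in $\M$. Then $Q$ is an algebraic branch solution there, unless $\ka$ is a Picard parameter and $\nu_2\in(\Q+\Q\tau)-\Q$. Here $\al$ is the period fixed up to sign by the basic loop.
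\item Suppose that all branches of $Q$ lie on an algebraic curve in $\M$. Then $Q$ is an algebraic solution, unless $\ka$ is a Picard parameter, $E$ has complex multiplication and $\nu\in\Q(\tau)^2-\Q^2$.
\end{enumerate}
In both parts, every excepted solution satisfies the hypothesis and has infinitely many of the branches in question.
\end{theorem}

\begin{corollary} \label{cor:values}
Consider a solution with $q\not\equiv0,1,z,\infty$, and count a pole as the value $\infty$.
\begin{enumerate}
\item If $\ka$ is not a Picard parameter, the solution is an algebraic branch solution around a fixed singular point if and only if the branches of $q$ around that point take finitely many values at $z_0$.
\item If $\ka$ is not a Picard parameter, or if $E$ has no complex multiplication, the solution is algebraic if and only if the branches of $q$ take finitely many values at $z_0$.
\end{enumerate}
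For $\ka=\ka^\circ$, the first equivalence fails at every $z_0$, and the second fails at every $z_0$ with complex multiplication.
\end{corollary}

\begin{remark}
For $z_0=3$ the $j$-invariant $21952/9$ is not an integer, so $E$ has no complex multiplication. Thus, whatever $\ka$ is, a solution $q$ with finitely many values at $z=3$ is algebraic. For $z_0=1/2$, on the other hand, we have $\ii\Lambda=\Lambda$, and each of the infinitely many branches of $\xi(\ii\al(z);z)$ has a pole at $z=1/2$.
\end{remark}

Theorem \ref{thm:main} concerns two particular subgroups of $\Gamma$. We treat all of them.

\begin{theorem} \label{thm:dense}
Let $Q$ be a non-Riccati solution and $H$ any subgroup of $\Gamma$. If $\ka$ is not a Picard parameter, the $H$-orbit of $Q$ is either finite or Zariski dense in $\M$. If $\ka$ is a Picard parameter, the orbit is Zariski dense if and only if the continuations of $(\ref{eqn:picard})$ along $H$ take infinitely many values at $z_0$.
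\end{theorem}

The last condition is made explicit in Theorem \ref{thm:picard}. Away from the Picard parameters, even a very thin set of branches on a curve forces finite branching.

\begin{theorem} \label{thm:count}
Suppose that $\ka$ is not a Picard parameter. Let $Q$ be a non-Riccati solution with infinite orbit under a loop $\ga$, let $C\subset\M$ be an algebraic curve, and put
\[
R(N)=\#\{\,0\le n\le N:\ \ga_*^nQ\in C\,\}.
\]
\begin{enumerate}
\item If $\ga$ is elementary, then $R(N)=O(\log N)$. More precisely, let $x$ be the trace of the linear monodromy of $Q$ around the two colliding poles. Then $R(N)=O(\log\log N)$ if $x\ne\pm2$, and $R(N)$ is bounded if $x\in(-2,2)$.
\item If $\ga$ is non-elementary, then $R(N)=o(N)$. If moreover $\ga_*^nQ$ leaves every compact set as $n\to+\infty$, then $R(N)=O(\log N)$.
\end{enumerate}
\end{theorem}

We do not know whether $R(N)$ is always bounded, as a full Skolem--Mahler--Lech theorem would assert.

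The main difficulty is that $\ga_*$ is a transcendental automorphism of $\M$. Hence the Zariski closure of an orbit need not be invariant, and the orbit itself is often discrete. The absence of invariant curves, proved by Cantat and Loray \cite{CL}, therefore does not settle the matter. Indeed it holds for Picard parameters as well. Our argument has three steps.
\begin{enumerate}
\item {\sl Formal periods}. Near an end of an algebraic curve in $\M$, all trace functions are expressed asymptotically by two formal series, uniformly in the direction of approach.
\item {\sl Divergence}. Unless $\ka$ is a Picard parameter, no change of variable makes both series convergent. The obstruction is the quartic polynomial which describes the single-valued solutions in \cite{Iwasaki}.
\item {\sl Counting}. Branches lying far out on the curve give lattice points close to the formal curve traced by the two series. Divergence forces these points to be sparse.
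\end{enumerate}

The first step uses classical asymptotic diagonalization \cite{Wasow}, and the second uses the Cauchy--Heine method from the theory of the Stokes phenomenon. The sectorial picture is close to that of Loray, Touzet and Voronin \cite{LTV} for neighborhoods of elliptic curves; see \cite{ELO} for its connection with the Riemann-Hilbert correspondence at infinity. The third step adapts the determinant method of Bombieri and Pila \cite{BP}, in the form that gave Wilkie's $\log\log$ bound \cite{Wilkie}. The final passage from finite orbits to algebraicity is Theorem \ref{thm:iwasaki}, which we use and do not reprove.

The article is organized as follows. The necessary facts on $\M$ and on cubic surfaces are collected in \S\ref{sec:phase}. Formal periods are constructed in \S\ref{sec:infinity} and shown to diverge in \S\ref{sec:divergence}. The two parts of Theorem \ref{thm:count} are proved in \S\ref{sec:elementary} and \S\ref{sec:nonelementary}. Picard parameters are treated in \S\ref{sec:picard}, and the remaining statements are deduced in \S\ref{sec:density}.

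\section{Phase Space and Cubic Surface} \label{sec:phase}

We use the following results of Inaba, Iwasaki and Saito, which are reviewed in \cite[\S\S2--5]{Iwasaki}.

\begin{theorem}[\cite{IIS1,IIS2}] \label{thm:IIS} \mbox{}
\begin{enumerate}
\item $\M_z(\ka)$ is a smooth irreducible quasi-projective surface. It is a fine moduli space of stable parabolic connections of rank two and odd degree on $\P^1$, with logarithmic poles at $0,1,z,\infty$. Their exponents are fixed by $\ka$, and their residues at $0,1,z$ have trace zero.
\item The function $q$ extends to a holomorphic map from the total space of the family $\M_z(\ka)$ to $\P^1$. On $\M_z(\ka)$ it is a morphism whose fibers over $\P^1-\{0,1,z,\infty\}$ are affine lines.
\item Linear monodromy defines a proper holomorphic map $\RH$ from $\M$ onto the cubic surface
\[
\Sol(\th):\quad x_1x_2x_3+x_1^2+x_2^2+x_3^2-\th_1x_1-\th_2x_2-\th_3x_3+\th_4=0,
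\]
where $\th$ depends on $\ka$. It is a minimal resolution of singularities, and its exceptional set consists of the Riccati solutions. It carries the nonlinear monodromy to the action of the pure mapping class group. The generators of this action and their inverses are polynomial automorphisms of $\C^3$ with coefficients in $\Z[\th]$.
\item One has $\th=(0,0,0,-4)$ exactly for the Picard parameters. For these, a B\"acklund transformation gives an algebraic isomorphism $\M_{z_0}(\ka)\to\M_{z_0}(\ka^\circ)$ commuting with the nonlinear monodromy.
\end{enumerate}
\end{theorem}

Since $\Sol(\th)$ is affine, every compact curve in $\M$ consists of Riccati solutions. A reducible representation is determined up to semisimplification by a choice of local eigenvalues. So the connections with reducible monodromy lie over finitely many points of $\Sol(\th)$, and form a compact subset of $\M$.

Let $\om\in\Lambda$ be primitive. A segment $[u_0,u_0+\om]$ avoiding $\frac12\Lambda$ is mapped by $\xi(\,\cdot\,;z_0)$ to a simple closed curve in $\P^1-\{0,1,z_0,\infty\}$. Let $x_\om=x_{-\om}:\M\to\C$ be the trace of the linear monodromy along it. Each nonzero class in $\Lambda/2\Lambda$ carries one of $\th_1,\th_2,\th_3$, which we write $\th_\om$. For every basis $\al,\be$ of $\Lambda$, the functions $x_\al,x_\be,x_{\al+\be}$ give a closed embedding of $\Sol(\th)$ in $\C^3$, and the Fricke relations hold (see \cite[\S2]{MPT}):
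\begin{gather}
x_{\al+\be}+x_{\al-\be}+x_\al x_\be=\th_{\al+\be}, \label{eqn:edge}\\
x_\al x_\be x_{\al+\be}+x_\al^2+x_\be^2+x_{\al+\be}^2-\th_\al x_\al-\th_\be x_\be-\th_{\al+\be}x_{\al+\be}+\th_4=0. \label{eqn:vertex}
\end{gather}

The monodromy of $\Lambda_z$ identifies the free group $\Gamma$ with $\Gamma(2)/\{\pm1\}$, where $\Gamma(2)\subset SL(\Lambda)$ is the congruence subgroup of level two. If $A$ is a matrix of $\ga^{-1}$, then
\begin{equation} \label{eqn:action}
x_\om(\ga_*Q)=x_{A\om}(Q);
\end{equation}
see \cite[\S\S1--2]{CL}. We choose the sign of $A$ so that $\tr A>0$. Then $\tr A=2$ for elementary loops and $\tr A>2$ for non-elementary ones.

The next computation is well known; compare \cite[\S\S4, 6]{Iwasaki} and \cite[\S3]{MPT}.

\begin{lemma} \label{lem:conic}
Let $\al,\be$ be a basis of $\Lambda$. At a point where $x_\al=-X-X^{-1}$ with $X\ne\pm1$, we have
\begin{equation} \label{eqn:conic}
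x_{\be+n\al}=c_n-YX^n-Y'X^{-n}\quad(n\in\Z),\qquad YY'=f_\al(x_\al),
\end{equation}
for some $Y,Y'\in\C$. Here $c_n$ depends only on the parity of $n$, and
\begin{gather*}
c_0=\frac{2\th_\be-x_\al\th_{\al+\be}}{4-x_\al^2},\qquad
c_1=\frac{2\th_{\al+\be}-x_\al\th_\be}{4-x_\al^2},\\
f_\al(x)=\frac{x^2-\th_\al x+\th_4}{x^2-4}+\frac{\th_\be^2+\th_{\al+\be}^2-\th_\be\th_{\al+\be}\,x}{(x^2-4)^2}.
\end{gather*}
One has $f_\al(\infty)=1$, and $f_\al\equiv1$ only if $\ka$ is a Picard parameter.
\end{lemma}

\proof By (\ref{eqn:edge}), the sequence $y_n=x_{\be+n\al}$ satisfies
\begin{equation} \label{eqn:rec}
y_{n+1}+x_\al y_n+y_{n-1}=\th_{\be+(n+1)\al},
\end{equation}
and $c_n$ is a particular solution. This gives the first formula. The point $(c_0,c_1)$ is the center of the conic (\ref{eqn:vertex}) in the $(y_0,y_1)$-plane. With $\delta_n=y_n-c_n$, the conic reads $\delta_0^2+\delta_1^2+x_\al\delta_0\delta_1=(4-x_\al^2)f_\al(x_\al)$. Its left side is $(\delta_1-X\delta_0)(\delta_1-X^{-1}\delta_0)=(4-x_\al^2)YY'$. Finally, comparing coefficients in $f_\al\equiv1$ gives $\th_\al=0$, $\th_4=-4$ and $\th_\be\th_{\al+\be}=\th_\be^2+\th_{\al+\be}^2=0$. \qed

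\section{Riemann-Hilbert Correspondence at Infinity} \label{sec:infinity}

Let $C\subset\M$ be a closed irreducible algebraic curve which is not compact. Its normalization is a compact Riemann surface with finitely many points removed. A small punctured disk around such a point is an {\sl end} of $C$, and the complement of the ends is compact. We parametrize an end, or a double cover of it, as $Q(t)$ with $t\to0$, and write $x_\om(t)=x_\om(Q(t))$. Put $F(\xi)=\xi(\xi-1)(\xi-z_0)$.

\begin{lemma} \label{lem:normal}
For a suitable parameter $t$ and an integer $m\ge1$, the function $x_\om(t)$ equals, up to a sign depending only on $\om$, the corresponding trace for a system
\begin{equation} \label{eqn:system}
\frac{d\mathbf y}{d\xi}=k\,B(\xi,t)\,\mathbf y,\qquad k=t^{-m}.
\end{equation}
Here $\tr B=0$, the entries of $FB$ are polynomials in $\xi$ with coefficients holomorphic at $t=0$, and $-F^2\det B=F+k^{-2}P_0$ for a polynomial $P_0(\xi)$ independent of $t$.
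\end{lemma}

\proof Over the function field of $C$ the universal bundle splits as $\mathcal O(n_1)\oplus\mathcal O(n_2)$. We may take $n_1>n_2$, since the degree is odd. In the corresponding frame over $\C$, horizontal sections satisfy
\[
\frac{d\mathbf y}{d\xi}=\frac1F\begin{pmatrix}a&b\\c&-a\end{pmatrix}\mathbf y,
\]
where $a,b,c$ are polynomials in $\xi$ with coefficients meromorphic in $t$. The trace vanishes because it has no finite residues and at most a logarithmic pole at infinity. The condition at infinity gives
\[
\deg a\le2,\qquad \deg b\le2+n_1-n_2,\qquad \deg c\le2-n_1+n_2 .
\]
The monodromy of $Q(t)$ is irreducible for small $t$, so $c\ne0$. Hence $n_1-n_2=1$, and $c$ is a section of $\mathcal O(1)$ with one zero $y(t)\in\P^1$. This is the zero of the second fundamental form of the subbundle $\mathcal O(n_1)$, so it does not depend on the coordinate or the frame.

We may assume $y(0)\ne\infty$. Otherwise, replace $\xi$ by $z_0/\xi$, and restore the trace condition by twisting with a fixed rank one connection having residues $\pm1/2$ at $0$ and $\infty$. The change of coordinate lifts to a translation of $E$, so it preserves the isotopy classes of our simple closed curves. The twist changes the traces only by signs.

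Triangular changes of frame now make $c=\xi-y$ and make $a$ independent of $\xi$. Put $P(\xi)=a^2+(\xi-y)b(\xi)$, a polynomial of degree at most four. Its values at $0,1,z_0$ are fixed by the exponents there. Its coefficient $\ell$ of $\xi^4$ is also fixed, because the residue at infinity is, up to sign, $\left(\begin{smallmatrix}-n_1&\ell\\1&-n_2\end{smallmatrix}\right)$. Therefore
\[
P=P_0+h(t)F,\qquad a^2=P(y),\qquad b=\frac{P(\xi)-P(y)}{\xi-y},
\]
with $P_0$ fixed and $h$ meromorphic. If $h$ were holomorphic at $t=0$, so would be the whole system. The traces would then be bounded, contradicting the properness of $\RH$. So $h$ has a pole, and on a double cover we can choose $t$ with $h=t^{-2m}=k^2$. A diagonal change of frame gives (\ref{eqn:system}) with
\[
B=\frac1F\begin{pmatrix}a/k&b/k^2\\ \xi-y&-a/k\end{pmatrix},
\]
which has the stated properties. \qed

For a formal Laurent series $\Psi$, let $\Psi^{[M]}$ be the sum of its terms of order less than $M$.

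\begin{theorem} \label{thm:wkb}
There is a homomorphism $\Lambda\to\C((t))$, $\om\mapsto V_\om$, with $V_\om\in\om k+\C[[t]]$, such that for every primitive $\om$ and every $M\ge1$,
\begin{equation} \label{eqn:wkb}
x_\om(t)=-2\cosh V_\om^{[M]}(t)+O\bigl(|t|^Me^{|\re(\om k)|}\bigr)\qquad(t\to0),
\end{equation}
uniformly in $\arg t$. In particular,
\begin{equation} \label{eqn:growth}
\log^+|x_\om(t)|=|\re(\om k)|+O(1).
\end{equation}
\end{theorem}

\proof Pull (\ref{eqn:system}) back to the line $u=u_0+s\om$, $s\in\R$. Since $(d\xi/du)^2=F$, we obtain $d\mathbf y/ds=\om k\tilde B(s,t)\mathbf y$. The matrix $\tilde B$ is smooth and $1$-periodic in $s$, holomorphic at $t=0$, and has eigenvalues $\pm(1+O(k^{-2}))$. Complex line bundles on a circle are trivial, so there are smooth periodic eigenvectors at $t=0$. The spectral projectors extend them holomorphically in $t$, and we normalize their determinant to be one. In this frame the coefficient matrix is
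\[
\om kJ+S(s,t),\qquad J=\operatorname{diag}(1,-1),
\]
where $S$ is periodic, traceless and holomorphic at $t=0$.

Suppose that the off-diagonal part $S^{\mathrm o}$ of $S$ is $O(t^j)$. The off-diagonal solution $T$ of $\om k[J,T]=-S^{\mathrm o}$ is $O(t^{j+m})$. The change of frame $e^T$ replaces $S$ by $S-S^{\mathrm o}+O(t^{j+m})$, which is again periodic and traceless. When we iterate this step, the integrals $\int_0^1S_{11}\,ds$ converge $t$-adically to a series $v_\om\in\C[[t]]$.

After finitely many steps, $S^{\mathrm o}=O(t^M)$ and $\int_0^1S_{11}\,ds=v_\om^{[M]}+O(t^M)$. For $0\le s'\le s\le1$, the propagator of the diagonal part from $s'$ to $s$ has norm $O(e^{|\re(\om k)|(s-s')})$. By variation of constants and Gronwall's inequality, the off-diagonal part changes the monodromy by $O(|t|^Me^{|\re(\om k)|})$. This proves (\ref{eqn:wkb}) with $V_\om=\om k+v_\om$, after adding $\pi\ii$ to $v_\om$ if the sign requires it. The case $M=1$ gives (\ref{eqn:growth}).

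It remains to arrange additivity. For $\ve=\pm1$ and fixed $\delta>0$, formula (\ref{eqn:wkb}) gives
\begin{equation} \label{eqn:sector}
x_\om(t)=-\exp\bigl(\ve V_\om^{[M]}(t)\bigr)\,\bigl(1+O(t^M)\bigr)\qquad\mbox{where}\quad\ve\re(\om k)\ge\delta|k| .
\end{equation}
Hence $V_{-\om}\equiv-V_\om$ modulo $2\pi\ii\Z$. Given a basis $\al,\be$, let $k$ tend to infinity along a ray on which $\re(\al k)$ and $\re(\be k)$ are positive. By (\ref{eqn:growth}), $x_{\al-\be}$ is exponentially smaller than $x_\al x_\be$ there. So (\ref{eqn:edge}) and (\ref{eqn:sector}) give $V_{\al+\be}\equiv V_\al+V_\be$ modulo $2\pi\ii\Z$. By the Euclidean algorithm, the homomorphism determined by one basis agrees with $V_\om$ modulo $2\pi\ii\Z$ at every primitive $\om$. We replace $V$ by this homomorphism. \qed

We call the series $V_\om$ the {\sl formal periods} of the end. Their leading terms already exclude invariant curves; compare \cite[Theorem D]{CL}.

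\begin{lemma} \label{lem:invariant}
If $\ga\ne1$, then $C\cap\ga_*^{-1}(C)$ meets every compact set in finitely many points.
\end{lemma}

\proof Otherwise the two closed irreducible analytic curves coincide. Then $\ga_*$ induces a biholomorphism of the normalization of $C$, which extends to the punctures. Replacing $\ga$ by a power, we may assume that it fixes an end, and acts there by $t\mapsto ct+O(t^2)$ with $c\ne0$. By (\ref{eqn:action}) and (\ref{eqn:growth}), we have $|\re(c^{-m}\om k)|=|\re((A\om)k)|$ for all $k\in\C$ and all primitive $\om$. Thus $|A\om|=|c|^{-m}|\om|$. Since $\det A=1$, the matrix $A$ is an isometry of the lattice, and so has finite order. This is impossible because $\Gamma$ is torsion-free. \qed

\section{Divergence of Formal Periods} \label{sec:divergence}

The following theorem separates the Picard parameters from all others.

\begin{theorem} \label{thm:divergence}
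Suppose that $\ka$ is not a Picard parameter, and consider any end of any algebraic curve in $\M$. There is no formal substitution $t=\psi(T)=cT+\cdots$, $c\ne0$, for which all the series $V_\om(\psi(T))$ converge.
\end{theorem}

\proof A homomorphism $\Lambda\to\C$ is a unique linear combination of $\om\mapsto\om$ and $\om\mapsto\bar\om$. So we can write
\begin{equation} \label{eqn:KU}
V_\om=\om K+\bar\om U,\qquad K\in k+\C[[t]],\quad U\in\C[[t]].
\end{equation}
Suppose that $\psi$ exists. Then $K\circ\psi$ and $U\circ\psi$ converge, and eliminating $T$ gives a convergent power series $\varphi$ with
\begin{equation} \label{eqn:phi}
U=\varphi\bigl(t\,(t^mK)^{-1/m}\bigr).
\end{equation}
We shall realize this identity on sectors and estimate its jumps between them.

{\sl Step 1: a fan.} By Lemma \ref{lem:conic}, for each primitive $\om$ there are $a_\om\ne0$ and an integer $d_\om\ge1$ with
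\[
\log f_\om(-X-X^{-1})=a_\om X^{-d_\om}\bigl(1+O(X^{-1})\bigr)\qquad(X\to\infty).
\]
Let $\rho$ be the minimum of $d_\om|\om|$ over primitive $\om$. Start from the four vectors $\pm\al,\pm\be$ given by a basis, and repeatedly insert the sum of each pair of neighbors. Every primitive vector eventually appears. After enough rounds we obtain a cyclic sequence $\om_j$, ordered counterclockwise, with three properties:
\begin{enumerate}
\item it contains every primitive vector of length at most $\rho$;
\item $\om_j,\om_{j+1}$ is a positively oriented basis with angle less than $\pi/3$;
\item one of $\om_j,\om_{j+1}$, namely the one inserted last, has length greater than $2\rho$.
\end{enumerate}
Put $d_j=d_{\om_j}$. Fix a large $r_0$. In the region $|k|\ge r_0$, let $R_j$ be the ray $\om_jk>0$, and let $\Sigma_j$ be the closed sector between $R_j$ and $R_{j+1}$. We use the same names for their preimages in the $t$-disk.

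On $\Sigma_{j-1}\cup\Sigma_j$ we have $\re(\om_jk)\ge|\om_jk|/2$. So (\ref{eqn:sector}) provides a holomorphic function $W_j(t)$ there with
\[
x_{\om_j}=-2\cosh W_j,\qquad W_j=V_{\om_j}^{[M]}+O(t^M)\quad\mbox{for all }M.
\]

{\sl Step 2: the failure of additivity.} We have $\om_{j-1}+\om_{j+1}=e_j\om_j$ for an integer $e_j$. On $R_j$ put $D_j=W_{j-1}+W_{j+1}-e_jW_j$. This tends to zero, since $V$ is additive. We claim that
\begin{equation} \label{eqn:defect}
D_j=\log f_{\om_j}(x_{\om_j})+o(e^{-\rho|k|})\qquad\mbox{on }R_j .
\end{equation}
Apply Lemma \ref{lem:conic} with $\al=\om_j$, $\be=\om_{j+1}$ and $X=e^{W_j}$. Then $c_n=O(X^{-1})$ and $f:=f_\al(x_\al)=1+O(X^{-1})$. By (\ref{eqn:conic}) and (\ref{eqn:sector}),
\[
Y=-\frac{(x_{\al+\be}-c_1)-X^{-1}(x_\be-c_0)}{X-X^{-1}}=e^{W_{j+1}}(1+o(1)).
\]
Hence $Y'':=Y'X^{e_j}=fX^{e_j}/Y=e^{W_{j-1}}(1+o(1))$. The cases $n=0$ and $n=-e_j$ of (\ref{eqn:conic}) now read
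\[
2\cosh W_{j+1}=Y+\frac1Y+O(X^{-1}),\qquad 2\cosh W_{j-1}=Y''+\frac1{Y''}+O(X^{-1}).
\]
As $Y$ and $Y''$ are large, it follows that $e^{W_{j+1}}=Y+O(X^{-1})$ and $e^{W_{j-1}}=Y''+O(X^{-1})$. Therefore
\[
D_j=\log f+O\bigl(|XY|^{-1}+|XY''|^{-1}\bigr).
\]
The two error terms are $O(\exp\{-(|\om_j|+|\om_{j\pm1}|/2)|k|\})$. By property 3, this proves (\ref{eqn:defect}).

{\sl Step 3: the jumps.} Define $K_j,U_j$ on $\Sigma_j$ by the equations $\om_lK_j+\bar\om_lU_j=W_l$ for $l=j,j+1$. They have the asymptotic expansions $K,U$. By (\ref{eqn:phi}), the function
\[
G_j=U_j-\varphi\bigl(t\,(t^mK_j)^{-1/m}\bigr)
\]
is $O(t^M)$ on $\Sigma_j$ for every $M$. On $R_j$, the homomorphism $\om\mapsto\om(K_j-K_{j-1})+\bar\om(U_j-U_{j-1})$ takes the values $0$ and $D_j$ at $\om_j$ and $\om_{j+1}$. If $\mathfrak a$ is the covolume of $\Lambda$, this gives
\[
K_j-K_{j-1}=\frac{\bar\om_jD_j}{2\ii\mathfrak a},\qquad
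U_j-U_{j-1}=-\frac{\om_jD_j}{2\ii\mathfrak a},\qquad
G_j-G_{j-1}=-\frac{\om_jD_j}{2\ii\mathfrak a}\,(1+O(t)).
\]
Let $\hat G_j(k)$ be the sum of $G_j(t)$ over the $m$ solutions of $t^{-m}=k$. On all $m$ rays above $R_j$ we have $W_j=\om_jk+\mathrm{const}+O(t)$, with the same constant. So (\ref{eqn:defect}) yields
\begin{equation} \label{eqn:jump}
\hat G_j-\hat G_{j-1}=b_j\,e^{-d_j\om_jk}+o(e^{-\rho|k|})\qquad\mbox{on }R_j,
\end{equation}
where $b_j\ne0$ if $d_j|\om_j|=\rho$, and $b_j=0$ otherwise. By property 1, some $b_j$ is nonzero.

{\sl Step 4: moments.} Each $\hat G_j$ is holomorphic on $\Sigma_j$ and decays faster than any power of $k$. Apply Cauchy's theorem to $\hat G_jk^n$ on $\Sigma_j$ and sum over $j$. The arcs on $|k|=r_0$ contribute $O(r_0^n)$, so
\[
\sum_j\int_{R_j}(\hat G_j-\hat G_{j-1})\,k^n\,dk=O(r_0^n)\qquad(n\to\infty).
\]
By (\ref{eqn:jump}), the left side is $n!\,\{\sum_jb_j(d_j\om_j)^{-n-1}+o(\rho^{-n})\}$. Hence
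\[
\sum_jb_j\Bigl(\frac{\rho}{d_j\om_j}\Bigr)^{n+1}\longrightarrow0 .
\]
For the indices with $b_j\ne0$, the numbers $\rho/(d_j\om_j)$ are distinct and have modulus one. So the mean square of this sequence is $\sum|b_j|^2>0$, a contradiction. \qed

\section{Elementary Loops} \label{sec:elementary}

For a sequence $t_n\to0$ and a formal Laurent series $\Psi$, we write $c_n\approx\Psi(t_n)$ if $c_n=\Psi^{[M]}(t_n)+O(|t_n|^M)$ for every $M$. This relation is compatible with sums, products and formal substitutions. We begin with a version of Wilkie's bound \cite{Wilkie} that needs only an asymptotic expansion.

\begin{lemma} \label{lem:lattice}
Let $\Psi\in\R((T))$ be divergent. Let $\mathcal J$ be a set of positive integers, and suppose that there are integers $w_j$ $(j\in\mathcal J)$ with $w_j\approx\Psi(j^{-1/m})$. Then $\#(\mathcal J\cap[1,N])=O(\log\log N)$.
\end{lemma}

\proof Algebraic series converge, so $\Psi$ is transcendental over $\R(T)$. Hence the $r=d^2$ series $T^{-ma}\Psi^b$ $(0\le a,b<d)$ are linearly independent over $\R$. Their span has a basis
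\[
g_l=T^{e_l}+(\mbox{higher terms}),\qquad -c_0d\le e_1<\dots<e_r,
\]
where $c_0$ depends only on $m$ and $\Psi$. Let $e_+$ be the sum of the positive $e_l$, and let $e_-$ be the sum of the absolute values of the negative ones. Then $e_-=O(d^2)$, whereas $e_+\ge d^4/4$ for large $d$. Fix $d$ with $e_+>2e_-$. It suffices to show that, for large $N$, the interval $[N,N^2]$ contains fewer than $r$ elements of $\mathcal J$.

Suppose that it contains distinct elements $j_1,\dots,j_r$. Put $T_i=j_i^{-1/m}$ and $\Delta_0=\det(T_i^{e_l})$. Expanding the determinant gives $|\Delta_0|\le r!\,N^{(2e_--e_+)/m}$, which tends to zero. We also have
\[
\Delta_0=\pm(T_1\cdots T_r)^{e_1}\,s_\mu(T_1,\dots,T_r)\prod_{i<i'}(T_i-T_{i'}),
\]
where $s_\mu$ is a Schur polynomial. It has nonnegative integer coefficients, and $|T_i-T_{i'}|\ge N^{-4}/m$. Thus $|\Delta_0|\ge N^{-c_1}$ for a constant $c_1$.

Now consider the integer $\Delta=\det(j_i^a\,w_{j_i}^b)$. Its entries are bounded by a fixed power of $N$. So, for a sufficiently large fixed $M>e_r$,
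\[
\Delta=c_2\det\bigl(g_l^{[M]}(T_i)\bigr)+O(N^{-c_1-1}),
\]
where $c_2\ne0$ comes from the change of basis. By multilinearity, the last determinant is $\Delta_0$ plus a fixed linear combination of determinants $\det(T_i^{e_l'})$ with $e_l'\ge e_l$ and $e'\ne e$. These inequalities persist when $e'$ is sorted. So each nonzero such determinant equals $\pm\Delta_0\,s_{\mu'}/s_\mu$ for a partition $\mu'\supsetneq\mu$. Pieri's rule gives $s_{\mu'}\le(T_1+\dots+T_r)^{|\mu'|-|\mu|}s_\mu$. Hence $\Delta=c_2\Delta_0(1+o(1))$, and $0<|\Delta|<1$ for large $N$. This is absurd. \qed

For the rest of this section and the next, we assume the hypotheses of Theorem \ref{thm:count} and put $Q_n=\ga_*^nQ$. These points are distinct. We call $n\ge0$ a {\sl return} if $Q_n\in C$. We may assume that $C$ is irreducible, and also that it is not compact, since $Q$ is not a Riccati solution. For a return on an end we write $Q_n=Q(t_n)$ and $k_n=t_n^{-m}$. We shall freely divide the returns into finitely many classes and estimate each infinite class separately.

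\medskip
\noindent{\it Proof of Theorem $\ref{thm:count}\,(1)$}. Choose a basis with $A\al=\al$ and $A\be=\be+e\al$, where $e\ne0$. Then $x=x_\al(Q)$ and, with $y_n=x_{\be+n\al}(Q)$,
\[
(x_\al,x_\be,x_{\al+\be})(Q_n)=(x,\,y_{en},\,y_{en+1}).
\]
By (\ref{eqn:growth}), $x_\al$ is not constant on $C$. So each compact set accounts for only finitely many returns, and it is enough to count the returns on one end, where $t_n\to0$. For these, (\ref{eqn:growth}) gives $\re(\al k_n)=O(1)$, and therefore
\begin{equation} \label{eqn:size}
|k_n|\asymp|\re(\be k_n)|=\log^+|y_{en}|+O(1).
\end{equation}

{\bf Case $x\in(-2,2)$.} In Lemma \ref{lem:conic} we have $|X|=1$. The orbit is then relatively compact, and there are finitely many returns.

{\bf Case $x=\pm2$.} The recurrence (\ref{eqn:rec}) gives $y_n=O(n^2)$. By (\ref{eqn:size}), a return $n\le N$ has $|k_n|=O(\log N)$. The function $x_\al(t)-x$ is holomorphic on a punctured disk, is not identically zero, and is $O(e^{|\al k|})$. By Jensen's formula on annuli, it has $O(r)$ zeros with $|k|\le r$. Hence $R(N)=O(\log N)$.

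{\bf Case $x\notin[-2,2]$.} Choose $X$ in Lemma \ref{lem:conic} with $|X^e|>1$. If $Y=0$, the forward orbit is relatively compact and we are done. Otherwise write $X=\exp\si$ and $Y=\exp\si'$. Up to relative errors that are exponentially small in $n$,
\[
x_\be(Q_n)=-\exp(\si'+en\si),\qquad x_{\al+\be}(Q_n)=-\exp(\si'+en\si+\si).
\]
By (\ref{eqn:size}) we have $|k_n|\asymp n$. The numbers $\re(\be k_n)$ and $\re((\al+\be)k_n)$ have this order of magnitude and a common sign $\ve$, which we may take to be constant. Comparison with (\ref{eqn:sector}) gives integers $j_n,l_n$ with
\begin{equation} \label{eqn:quantize}
\si+2\pi\ii j_n\approx\ve V_\al(t_n),\qquad \si'+en\si+2\pi\ii l_n\approx\ve V_\be(t_n).
\end{equation}
In particular $|j_n|\asymp n$.

Fix the sign $\pm$ of $j_n$ and put $T_n=|j_n|^{-1/m}$. The equation
\[
\ve V_\al(\psi(T))=\si\pm2\pi\ii\,T^{-m}
\]
has $m$ formal solutions $\psi=cT+\cdots$, distinguished by their nonzero leading coefficients. After a further division into classes, the first relation in (\ref{eqn:quantize}) gives $t_n\approx\psi(T_n)$ for one of them. Since $V_\al\circ\psi$ converges, Theorem \ref{thm:divergence} shows that $V_\be\circ\psi$ diverges. As $\re\si\ne0$, we can write
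\[
\ve V_\be\circ\psi=\si'+e\si\Psi_1+2\pi\ii\Psi_2,\qquad\Psi_1,\Psi_2\in\R((T)),
\]
and at least one of $\Psi_1,\Psi_2$ diverges. The second relation in (\ref{eqn:quantize}) becomes $n\approx\Psi_1(T_n)$ and $l_n\approx\Psi_2(T_n)$. Thus $j_n$ determines $n$ when $n$ is large, and Lemma \ref{lem:lattice} gives $R(N)=O(\log\log N)$. \qed

\section{Non-Elementary Loops} \label{sec:nonelementary}

Now $A$ has eigenvalues $\lam>1$ and $\lam^{-1}$, with eigenlines of irrational slope. We need the fact that the dynamics near infinity is very close to a monomial map. This goes back to \cite{IU,Cantat}. We derive the form that we need by an argument on Markoff maps in the style of \cite{Bowditch,MPT}.

Fix a large constant $\mu_0\ge4$ depending on $\th$. We say that a basis $\al,\be$ is {\sl escaping} at a point of $\M$ if
\[
\mu:=\min(|x_\al|,|x_\be|)\ge\mu_0\qquad\mbox{and}\qquad|x_{\al+\be}|\ge|x_{\al-\be}| .
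\]

\begin{lemma} \label{lem:escape}
If $\al,\be$ is escaping, then $x_{\al+\be}=-x_\al x_\be(1+O(\mu^{-2}))$, with a constant depending only on $\th$. The bases $\al,\al+\be$ and $\al+\be,\be$ are also escaping. For coprime $a,b\ge0$ one has $|x_{a\al+b\be}|\ge2(\mu/2)^{a+b}$.
\end{lemma}

\proof By (\ref{eqn:edge}) and (\ref{eqn:vertex}), the numbers $x_{\al\pm\be}$ have sum $\th_{\al+\be}-x_\al x_\be$ and product $O(|x_\al|^2+|x_\be|^2)$. The larger has modulus at least $|x_\al x_\be|/3$, so the smaller is $O(|x_\al x_\be|\mu^{-2})$. This proves the first assertion, and gives $|x_{\al+\be}|\ge|x_\al x_\be|/2$. By (\ref{eqn:edge}), $|x_{2\al+\be}|\ge|x_\al x_{\al+\be}|-|x_\be|-|\th_\be|\ge|x_\be|$. So $\al,\al+\be$ is escaping, and likewise $\al+\be,\be$. The last assertion follows by induction. \qed

\begin{lemma} \label{lem:monomial}
Suppose that the points $Q_n\in C$, $n\ge0$, do not lie in a compact set. Then there are a basis $\al,\be$ which is escaping at $Q_n$ for all large $n$, a homomorphism $L:\Lambda\to\C$ and a constant $c>0$ such that, for $\om=\al,\be$,
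\[
x_\om(Q_n)=-\exp\bigl(L(A^n\om)\bigr)\bigl(1+O(e^{-c\lam^n})\bigr),\qquad\re L(A^n\om)\asymp\lam^n .
\]
\end{lemma}

\proof Take returns $n_i$ on one end such that $t_{n_i}\to0$ and $k_{n_i}/|k_{n_i}|$ has a limit $\vartheta$. The real linear form $\om\mapsto\re(\vartheta\om)$ is positive on some eigenvector $v$ of $A$. Choose a basis $\al,\be$ whose cone contains $v$ in its interior. Take the cone so thin that the form is positive on it and that it avoids the other eigenline. By (\ref{eqn:growth}), this basis is escaping at $Q_{n_i}$ for large $i$, with $\mu\to\infty$.

If $Av=\lam^{-1}v$, then $A^{-1}$ maps the cone into itself. Lemma \ref{lem:escape} then gives $|x_\al(Q)|=|x_{A^{-n_i}\al}(Q_{n_i})|\to\infty$, which is absurd. So $Av=\lam v$, and $A$ maps the cone into itself. Consequently $A\al,A\be$ is obtained from $\al,\be$ by a fixed finite sequence of the two moves in Lemma \ref{lem:escape}. By (\ref{eqn:action}) and that lemma, $\al,\be$ is escaping at $Q_n$ for all large $n$, and $\log|x_\om(Q_n)|\ge c'\lam^n$ for $\om=\al,\be$ and some $c'>0$.

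Apply the first assertion of Lemma \ref{lem:escape} along these moves. We obtain homomorphisms $L_n:\Lambda\to\C$ with $x_\om(Q_n)=-\exp L_n(\om)$ for $\om=\al,\be$, and with $L_{n+1}=L_n\circ A+O(e^{-c'\lam^n})$. Then $L_n\circ A^{-n}$ converges to some $L$, and $L_n=L\circ A^n+O(e^{-c\lam^n})$ for $0<c<c'$. \qed

\noindent{\it Proof of Theorem $\ref{thm:count}\,(2)$}. Suppose first that the points $Q_n\in C$ lie in a compact set. By Lemma \ref{lem:invariant}, for each $d\ge1$ there are only finitely many $n$ such that $n$ and $n+d$ are both returns. Hence $R(N)=o(N)$. If moreover $Q_n$ leaves every compact set, then $R(N)$ is bounded.

In the remaining case Lemma \ref{lem:monomial} applies, and we prove that $R(N)=O(\log N)$. All large returns lie on ends, and we fix one end. By (\ref{eqn:growth}), the numbers $|\re(\al k_n)|$, $|\re(\be k_n)|$ and $|k_n|$ have order $\lam^n$. Since $|x_{\al+\be}|\asymp|x_\al x_\be|$ at $Q_n$, the two real parts have a common sign $\ve$, which we fix. By (\ref{eqn:sector}), there are homomorphisms $\chi_n:\Lambda\to2\pi\ii\Z$ with
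\[
\ve L(A^n\om)+\chi_n(\om)\approx V_\om(t_n)\qquad(\om\in\Lambda).
\]
Decompose both sides as in (\ref{eqn:KU}). Each $\chi_n$ has the form $\om\mapsto\bar\om\ell_n-\om\bar\ell_n$, with $\ell_n$ in a fixed lattice $\Lambda'\subset\C$. The components of $L\circ A^n$ are linear combinations of $\lam^n$ and $\lam^{-n}$. So there are constants $a,b,a',b'$, with $a\ne0$, such that up to errors $O(|t_n|^M)$,
\begin{gather}
K^{[M]}(t_n)+\overline{U^{[M]}(t_n)}=a\lam^n+b\lam^{-n}, \label{eqn:real}\\
U^{[M]}(t_n)=a'\lam^n+b'\lam^{-n}+\ell_n. \label{eqn:modlattice}
\end{gather}

Put $s_n=\lam^{-n/m}$. After division into classes, $t_n/s_n$ tends to an $m$-th root $c$ of $1/a$. Write $K=k+K_0$. Then (\ref{eqn:real}) says that, to all orders,
\[
t_n=cs_n\Bigl\{1+a^{-1}s_n^m\bigl(bs_n^m-K_0(t_n)-\overline{U(t_n)}\bigr)\Bigr\}^{-1/m}.
\]
Since $s_n$ is real, substituting an expansion of $t_n$ in powers of $s_n$ on the right produces a longer one. Thus $t_n\approx\psi(s_n)$ for a formal series $\psi=cs+\cdots$. Write $U(\psi(s))=\sum u_js^j$. Then (\ref{eqn:real}) gives
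\[
K(\psi(s))=as^{-m}+bs^m-\sum\bar u_js^j .
\]
By Theorem \ref{thm:divergence}, the series $\sum u_js^j$ diverges. In particular there is a least index $r\notin\{0,m\}$ with $u_r\ne0$.

Let $n+d_i$, with $0=d_0<d_1<d_2<d_3=D$, be four returns of our class. The numbers $p_d=\lam^d+\lam^{-d}$ are integers. For $y\in\C^4$, let $\Delta(y)$ be the determinant with rows $(1,p_{d_i},p_{d_i+1},y_i)$. This is a linear form in $y$ with integer coefficients of size $O(\lam^{2D})$. It is a fixed nonzero multiple of the determinant with rows $(1,\lam^{d_i},\lam^{-d_i},y_i)$. Apply it to (\ref{eqn:modlattice}) with $M=r+1$. The terms involving $a'$, $b'$, $u_0$ and $u_m$ disappear, and we get
\begin{equation} \label{eqn:four}
\Delta\bigl((\ell_{n+d_i})_i\bigr)=u_rs_n^r\,\Delta\bigl((\lam^{-rd_i/m})_i\bigr)+O(\lam^{2D}s_n^{r+1}).
\end{equation}
The four positive numbers $1,\lam,\lam^{-1},\lam^{-r/m}$ are distinct. The determinant on the right of (\ref{eqn:four}) is a fixed multiple of their Vandermonde determinant times a Schur polynomial in them of degree at most $3D$. Its modulus therefore lies between $\lam^{-c_1D}$ and $\lam^{c_1D}$ for a constant $c_1$.

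If $D\le\delta n$ with $\delta>0$ small, the right side of (\ref{eqn:four}) is nonzero for large $n$ and tends to zero. But the left side belongs to $\Lambda'$. So for large $n$ the interval $[n,(1+\delta)n]$ contains at most three returns of our class, and $R(N)=O(\log N)$. \qed

\section{Picard Solutions} \label{sec:picard}

By Theorem \ref{thm:IIS}\,(4) it suffices to consider $\ka=\ka^\circ$. The non-Riccati solutions are then given by Picard's formula (\ref{eqn:picard}); see \cite{Mazzocco,CL}. We view the label as the point $\nu=\al\otimes\nu_1+\be\otimes\nu_2$ of
\[
\mathbf G=(\Lambda\otimes_\Z\C)/\Lambda .
\]
The nonlinear monodromy becomes the linear action of $\Gamma(2)$.

Let $\zeta$ be the Weierstrass zeta function of $\Lambda$, and let $\eta_\om=\zeta(u+\om)-\zeta(u)$ be its quasi-periods. By Legendre's relation,
\[
u(\nu)=\nu_1\al+\nu_2\be,\qquad\eta(\nu)=\nu_1\eta_\al+\nu_2\eta_\be
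\]
are linear coordinates on $\Lambda\otimes\C$. We give $\mathbf G$ its classical algebraic structure as the universal vector extension of $E$. It is a commutative algebraic group with projection $u:\mathbf G\to E$ and function field $\C(\wp(u),\wp'(u),\zeta(u)-\eta)$. Analytically it is $(\C^\times)^2$.

Differentiating the elliptic integral that defines (\ref{eqn:picard}) gives
\[
q'(z_0)=c\,\wp'(u)\,(\zeta(u)-\eta)+(\mbox{an elliptic function of }u),\qquad c\ne0 .
\]
So the holomorphic map $\mathbf G-\mathbf G[2]\to\M$, which sends a label to its solution, is algebraic and dominant. Its nonempty fibers are the pairs $\pm\nu$. Hence an orbit in $\M$ is finite, or Zariski dense, exactly when the corresponding orbit in $\mathbf G$ is. Moreover, $q$ takes finitely many values at $z_0$ exactly when the latter orbit has finite image in $E$.

\begin{lemma} \label{lem:torsion}
Let $A\in SL(\Lambda)$ have trace greater than $2$. If $\{A^n\nu:n\in\Z\}$ is not Zariski dense in $\mathbf G$, then $u(A^n\nu)\in\Q\Lambda$ for all $n$.
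\end{lemma}

\proof Let $\lam>1$ be the larger eigenvalue. We may replace $A$ by a nonzero power, since this does not change the field $\Q[A]$. We may also replace $\nu$ by a nonzero integer multiple.

Suppose first that $\nu\notin\Lambda\otimes\R$. After inverting $A$ if necessary, $A^n\nu$ leaves every compact subset of $\mathbf G$ as $n\to+\infty$. An algebraic curve has finitely many ends, so the images $u_n\in E$ of these points have finitely many accumulation points. They satisfy
\begin{equation} \label{eqn:linrec}
u_{n+1}+u_{n-1}=(\tr A)\,u_n .
\end{equation}
Thus $(u_n,u_{n+1})$ is an orbit of an automorphism of $E^2$ with a finite limit set, and so converges to a periodic cycle. Passing to a power of $A$, we may assume that $u_n$ converges. By (\ref{eqn:linrec}) the limit is killed by $\tr A-2$. Passing to a multiple of $\nu$, we may assume that it is zero.

Write $u(A^n\nu)=\om_n+\epsilon_n$ with $\om_n\in\Lambda$ and $\epsilon_n\to0$. For large $n$ both summands satisfy (\ref{eqn:linrec}), and hence so does $\eta(A^n\nu)-\eta_{\om_n}$. So the representative $A^n\nu-\om_n$ has coordinates
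\[
(u,\eta)=(c\lam^{-n},\ a\lam^n+b\lam^{-n})
\]
for some constants $a,b,c$. If $c=0$, then $u_n=0$ for large $n$, hence for all $n$, as required.

Suppose that $c\ne0$. Take a nonzero polynomial $P$ such that $P(\wp(u),\zeta(u)-\eta)$ vanishes on the orbit wherever it is defined. The meromorphic function $P(\wp(u),\zeta(u)-ac/u-bu/c)$ has zeros accumulating at $u=0$, so it vanishes identically. Fix a general $u$ and translate it by $\om\in\Lambda$. The second argument takes only finitely many values, so $\eta_\om-b\om/c$ is bounded. Being additive in $\om$, it is zero. This contradicts Legendre's relation.

Suppose next that $\nu\in\Lambda\otimes\R$. If its orbit in $\mathbf G$ is finite, then $\nu\in\Lambda\otimes\Q$ and we are done. Otherwise the orbit is an infinite subset of a compact real torus, and lies on an algebraic curve. By the pigeonhole principle, there are an irreducible component $C'$ of this curve and $d\ge1$ such that $C'\cap A^{-d}C'$ contains infinitely many points of the orbit. By compactness, $A^dC'=C'$. The first case then applies to $A^d$ and to each of the uncountably many non-real points $\nu'\in C'$. It gives $u(\nu'),u(A^d\nu')\in\Q\Lambda$. But $u$ and $u\circ A^d$ are linear coordinates, because the eigenlines of $A^d$ are real and the kernel of $u$ is not. So there are only countably many such $\nu'$, a contradiction. \qed

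A nontrivial subgroup of $\Gamma$ is either infinite cyclic or non-abelian. In the latter case it contains a non-elementary loop.

\begin{theorem} \label{thm:picard}
Let $H\subset\Gamma$ be a nontrivial subgroup. The $H$-orbit of the solution $(\ref{eqn:picard})$ fails to be Zariski dense if and only if $q(z_0)$ takes finitely many values on it. The precise conditions are as follows.
\begin{center}\upshape
\begin{tabular}{|l|c|c|}
\hline
subgroup $H$ & finite orbit & finitely many values \\ \hline\hline
cyclic, elementary generator fixing $\pm\al$ & $\nu_2\in\Q$ & $\nu_2\in\Q+\Q\tau$ \\ \hline
cyclic, non-elementary generator $A$ & $\nu\in\Q^2$ & $u(\nu),\,u(A\nu)\in\Q\Lambda$ \\ \hline
non-abelian & $\nu\in\Q^2$ & $\nu_1,\nu_2\in\operatorname{End}(E)\otimes\Q$ \\ \hline
\end{tabular}
\end{center}
\end{theorem}

\proof An orbit with finite image in $E$ is certainly not dense.

In the first row, the generator sends $\be$ to $\be+e\al$ with $e\ne0$. Up to sign, the orbit is a coset of the cyclic subgroup of $\mathbf G$ generated by $\al\otimes e\nu_2$. This subgroup is finite exactly when $\nu_2\in\Q$, and has finite image in $E$ exactly when $\nu_2\al\in\Q\Lambda$. If the image is infinite, the Zariski closure of the subgroup maps onto $E$. It cannot have dimension one, since $(\C^\times)^2$ contains no elliptic curve. So it is $\mathbf G$.

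In the other rows, $H$ contains a matrix $A$ of trace greater than $2$. As $A^d-1$ is invertible over $\Q$ for $d\ge1$, the orbit is finite exactly when $\nu\in\Q^2$. Let $\mathcal O\subset\operatorname{End}_\Z(\Lambda)$ be the additive span of the matrices in $H$. If the orbit is not dense, then Lemma \ref{lem:torsion}, applied to each of its points, gives $u(\mathcal O\nu)\subset\Q\Lambda$. This inclusion in turn makes the image in $E$ finite, because $\mathcal O$ is finitely generated. Finally, $\mathcal O\otimes\Q$ is the field $\Q+\Q A$ in the second row, and the full matrix algebra in the third. In the latter case the inclusion says that $\nu_i\Lambda\subset\Q\Lambda$ for $i=1,2$. \qed

\section{Infinite Branching Implies Density} \label{sec:density}

To pass from one loop to an arbitrary subgroup we use a standard $p$-adic argument going back to Skolem; see \cite{Bell,Whang} for general statements about polynomial maps.

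\begin{lemma} \label{lem:burnside}
If a non-Riccati solution $Q$ has infinite orbit under a subgroup $H\subset\Gamma$, then it has infinite orbit under a single element of $H$.
\end{lemma}

\proof Since $\RH$ is injective outside the Riccati locus, we may work with $x=\RH(Q)\in\C^3$. By Cassels' theorem \cite{Cassels}, a finitely generated subring of $\C$ embeds into $\Z_p$ for some prime $p$. We apply this to $\Z[\th,x]$. The free group $\Gamma$ then acts on $\Z_p^3$ by polynomial automorphisms. Those $g$ with
\[
g(x)\equiv x\pmod{p^4},\qquad Dg(x)\equiv I\pmod{p^2}
\]
form a subgroup $\Gamma'$ of finite index. As the $H$-orbit is infinite, some element of $H\cap\Gamma'$ moves $x$. If its orbit were finite, then $x$ would have prime period under a power $g\in\Gamma'$ of it.

Put $\tilde g(w)=p^{-2}\{g(x+p^2w)-x\}$. The coefficients of $\tilde g(w)-w$ lie in $p^2\Z_p$. Let $a$ be the valuation of the nonzero vector $v=\tilde g(0)$. For $w\in p^a\Z_p^3$ we have $\tilde g(w)\equiv w+v$ modulo $p^{a+2}$. Hence $\tilde g^n(0)\equiv nv$ modulo $p^{a+2}$, which is nonzero for every prime $n$. This is a contradiction. \qed

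\noindent{\it Proof of Theorem $\ref{thm:dense}$}. For Picard parameters this follows from Theorem \ref{thm:picard}. For the others, suppose that the $H$-orbit is infinite. By Lemma \ref{lem:burnside} it contains an infinite orbit of one loop. By Theorem \ref{thm:count} we have $R(N)=o(N)$ for every algebraic curve, so no such curve contains the orbit. \qed

\noindent{\it Proof of Theorem $\ref{thm:main}$}. Let $H$ be the group generated by the basic loop, or all of $\Gamma$. If $\ka$ is not a Picard parameter, the orbit is finite by Theorem \ref{thm:dense}. If $\ka$ is a Picard parameter, the infinite orbits lying on a curve are described by the first and third rows of Theorem \ref{thm:picard}. They are exactly the stated exceptions, since $\operatorname{End}(E)\otimes\Q$ is $\Q(\tau)$ when $E$ has complex multiplication and $\Q$ otherwise. For finite orbits we conclude by Theorem \ref{thm:iwasaki}. \qed

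\noindent{\it Proof of Corollary $\ref{cor:values}$}. Finitely many branches obviously have finitely many values. Conversely, if there are finitely many values, the branches lie on finitely many fibers of $q:\M\to\P^1$. For a non-Riccati solution we apply Theorem \ref{thm:main}.

For a Riccati solution it suffices, by Theorem \ref{thm:iwasaki}, to show that the orbit is finite. Suppose that it is infinite. Then $q$ is constant on an irreducible compact curve containing infinitely many branches. The Painlev\'e flow carries this curve to a compact curve in $\M_z(\ka)$ for each $z$ near $z_0$, on which $q$ still has degree zero. So each of these curves lies in a fiber of $q$. By Theorem \ref{thm:IIS}\,(2), that fiber is over $0$, $1$, $z$ or $\infty$. Hence $q\equiv0$, $1$, $z$ or $\infty$, contrary to the hypothesis.

The failure of the two equivalences for $\ka=\ka^\circ$ is again read from the first and third rows of Theorem \ref{thm:picard}. \qed

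\end{document}
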